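# A higher rank Makanin–Razborov diagram for the automorphisms of an arbitrary hierarchically hyperbolic group

Claude

*Autonomous unpublished manuscript*

**Abstract.** Sela associated a higher rank Makanin–Razborov diagram with the automorphisms of a colorable hierarchically hyperbolic group that satisfies weak acylindricity conditions. We construct a diagram for every hierarchically hyperbolic group, with neither assumption. It is a single finite collection of resolutions, each with one modular step, and every automorphism factors through it. The groups in these resolutions are canonical and locally compact. An example shows that quotient groups and virtually abelian splittings do not suffice in this generality.

&nbsp;

An automorphism of a one-ended hyperbolic group becomes short after it is composed with Dehn twists and mapping classes that come from the JSJ decomposition ([Pa], [Ri-Se], [Le]). Sela extended this picture to some hierarchically hyperbolic groups (HHGs). He constructed finitely many collections of resolutions, such that the action on the domains, twisted by any automorphism, factors through one of them and ends in an action of bounded displacement ([Se1], Theorems 2.7, 3.3 and 3.4).

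These theorems and their sequel [Se2] assume that the group is colorable, and that its actions on the domains and on the projection complexes are weakly acylindrical. Both assumptions can fail ([Ha], [Bu-Moz]). The diagram is obtained by a compactness argument, and it is not canonical.

We remove all these assumptions (Theorem 4.3). With an arbitrary HHG $G$ we associate finitely many orbits of *flags*, which account for all its unbounded domains. A flag whose space is not a quasi-line carries a locally compact group $H$ that acts on a hyperbolic space. These groups depend only on the abstract group $G$, and $\mathrm{Aut}(G)$ permutes them. Each one-ended piece of $H$ has a fixed decomposition over two-ended subgroups. On that piece, every automorphism of $G$ is a modular automorphism followed by a map of uniformly bounded displacement.

When the domain stabilizer acts weakly acylindrically, $H$ is discrete and the edge groups are virtually cyclic. For a product of $m$ hyperbolic spaces the flags are the $m$ factors, and one $m$-collection replaces the finitely many of [Se1, Theorem 2.7].

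We deduce that every HHG with infinite outer automorphism group acts with unbounded orbits on a finite dimensional CAT(0) cube complex. If it is colorable, then it virtually splits (Theorem 5.1).

Our diagram is indexed by flags and not by projection complexes, which require a coloring. As in [Se1], the modular automorphisms are not required to lift to $G$, and we do not prove that $\mathrm{Aut}(G)$ is finitely generated. Our arguments use invertibility, so they do not extend the results of [Se1, §4] on general homomorphisms.

The closest work besides Sela's is Fioravanti's. For special groups he used the maximal product subgroups to construct invariant decompositions and generators of the outer automorphism group ([Fi1], [Fi2]). Balasubramanya and Fernós obtained canonical product decompositions from acylindrical actions on products [Ba-Fe]. Our locally compact groups are topological completions of the kind studied by Margolis [Ma], following Furman and Whyte. The treatment of rigid vertex groups follows Paulin and Levitt.

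The first section shows that the statement of [Se1] must change when acylindricity is dropped. Sections 2 and 3 construct the flags and their completions. Section 4 constructs the diagram, and the last section applies it to f.g. subgroups.

## §1. Automorphisms of a lattice in a product of trees

The *displacement* of an isometric action $\psi$ of a group with a given generating set $S$ is $\inf_x\sup_{s\in S}d(x,\psi(s)x)$. An isometry is *quasi-trivial* if it moves all points by a bounded amount.

In [Se1, Definition 2.6], a twisted action of a finite index subgroup factors through a resolution if it is a composition of quotient maps, modular automorphisms of virtually abelian decompositions, and a terminal quasi-action of bounded displacement. The kernels must act quasi-trivially.

**Proposition 1.1.** *There is a group $G$ that acts properly and cocompactly on a product of trees $T\times T_2$, preserving the factors, such that for every finite index subgroup $G_0$:*

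1. *no non-trivial element of $G_0$ acts quasi-trivially on $T$;*
2. *$G_0$ does not split over a virtually abelian subgroup;*
3. *the actions of $G_0$ on $T$, twisted by $\mathrm{Aut}(G)$, have unbounded displacements.*

*Proof:* Let $\Gamma$ be a torsion-free simple cocompact lattice in a product of regular trees $T_1\times T_2$ [Bu-Moz]. The stabilizer $A$ of a vertex of $T_1$ is f.g., free and non-abelian. Put $G=\Gamma*_A(A\times F(a,b))$.

Let $T$ be the Bass–Serre tree of the graph of groups obtained from $\Gamma\backslash T_1$ by attaching two loops with edge group $A$. It is locally finite. The group $G$ acts on $T_2$ through the retraction to $\Gamma$, and the vertex stabilizers of $T$ act properly and cocompactly on $T_2$. So the action on $T\times T_2$ is proper and cocompact.

The kernel of the action on $T$ lies in $A$ and is normal in $\Gamma$, so it is trivial. All valences in $T$ are at least 3, and (1) follows. The automorphisms $a\mapsto ab^n$ give (3).

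Suppose that $G_0$ acts on a tree with virtually abelian edge stabilizers. A non-abelian free subgroup preserves no line and fixes at most one vertex. Now $G_0$ contains $A\times F'$, with $F'$ of finite index in $F(a,b)$. Since $A$ preserves no axis, $F'$ is elliptic. Its unique fixed vertex is fixed by $A$, and hence by $G_0$, which commensurates $A$. ∎

For this HHG, all the quotient maps in a resolution for $T$ are isomorphisms by (1), and all the modular automorphisms are inner by (2). By (3), finitely many resolutions cannot suffice. So [Se1, Theorem 2.7] is false without its acylindricity assumption. However, $A$ has compact closure in $\mathrm{Aut}(T)$. This suggests replacing finite subgroups by compact ones.

## §2. The flags of an HHG

We use the definitions of [BHS2], with the notation $\mathcal CV,\ \pi_V,\ d_V,\ \rho^U_V,\ \sqsubseteq,\ \perp$. We freely use the uniqueness and bounded geodesic image (BGI) axioms, the Behrstock inequality, the distance formula, hierarchy paths, coarse medians, and the coarse simple connectivity of a hierarchically hyperbolic space (HHS).

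Let $G$ be an infinite HHG. The bounded spaces $\mathcal CV$ are uniformly bounded, and **a domain will always mean an unbounded one**. We fix $\kappa$ larger than these diameters, the structural constants, and the threshold of the distance formula.

The *level* of a domain is the maximal length of a nested chain of domains below it. A *family* is a set of pairwise orthogonal domains. Families have bounded size. We need the following results.

**(F1)** ([BHS2], Lemma 2.5.) For every $C$ there is $n$ such that, if $d_{U_i}(x,y)>\kappa$ for $n$ distinct domains $U_i$, then $d_V(x,y)>C$ for some $V$ that properly contains one of them.

**(F2)** ([BHS2], §3 and §5.) The coordinates nested in $W$ form an HHS $F_W$, and $G\to F_W$ is coarsely onto. For a family $\mathcal U$, let $P_{\mathcal U}$ be the set of $x\in G$ with $d_V(x,\rho^U_V)\le\kappa$ whenever $V$ is transverse to, or properly contains, some $U\in\mathcal U$. Given $y\in G$ and points $x_U\in F_U$, some point of $P_{\mathcal U}$ agrees, up to a uniform error, with $x_U$ below each $U\in\mathcal U$, and with $y$ on the domains orthogonal to all of $\mathcal U$.

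**(F3)** ([Pe-Sp], Theorem 5.1.) For any $A\le G$, the maximal domains to which $A$ has unbounded projection form an $A$-invariant family, the *eyries* of $A$. If $A$ is cyclic, then its bounded projections are uniformly bounded ([DHS], Lemma 6.6).

**(F4)** ([ABD], Theorems 3.7 and 4.4 and the appendix.) In an HHS whose bounded spaces are uniformly bounded, cone off the regions $F_V$ of those domains $V$ that are orthogonal to some domain. The result $X$ is hyperbolic, and its distance formula involves exactly the remaining domains. There is a second HHS structure on the original space with top space $X$. Its other domains are the coned ones, with unchanged projections and relations.

In any HHS, a quasigeodesic is Morse if it is *thin*, that is, if its projections to all spaces but the top one are uniformly bounded. By BGI, a Lipschitz path that projects to a quasigeodesic of the top space is thin.

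**(F5)** ([HHP], Theorem A.) An HHS is quasi-isometric to an injective metric space, equivariantly under its automorphisms. In an injective space, groups with bounded orbits have fixed points [La], and finite tuples have symmetric, equivariant, 1-Lipschitz barycenters [De].

We call $W$ *homogeneous* if $\mathrm{Stab}(W)\to F_W$ is coarsely onto. For a family $\mathcal U$, possibly empty, let $\mathcal U^\perp$ be the set of maximal domains among those orthogonal to all of $\mathcal U$.

**Lemma 2.1.**

1. *$\mathcal U^\perp$ is a family of homogeneous domains.*
2. *There are finitely many orbits of families $\mathcal W$ of homogeneous domains with $\mathcal W^\perp=\emptyset$. For each of them, $\mathrm{Stab}(\mathcal W)$ is at finite Hausdorff distance from $P_{\mathcal W}$, and is quasi-isometric to $\prod_{W\in\mathcal W}F_W$.*

*Proof:* Let $Z_R(\mathcal U)$ be the set of $z\in G$ for which some $z'$ satisfies $d(z,z')\le R$ and $d_U(z,z')>\kappa$ for all $U\in\mathcal U$. By the distance formula, for such $z$ the family $z^{-1}\mathcal U$ belongs to a finite set that depends only on $R$. Hence $Z_R(\mathcal U)$ lies in finitely many cosets $\mathrm{Stab}(\mathcal U)z$.

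(1) In each $F_U$, $U\in\mathcal U$, fix two points that are far apart in $\mathcal CU$. Apply (F2) to both choices. For some $R$, every $y\in G$ then agrees coarsely with a point of $Z_R(\mathcal U)$ on all domains orthogonal to $\mathcal U$. So $A=\mathrm{Stab}(\mathcal U)$ maps coarsely onto $F_V$ for every such domain $V$.

Since $A$ preserves $P_{\mathcal U}$, each eyrie of $A$ is nested in a member of $\mathcal U$ or is orthogonal to all of them. Therefore the members of $\mathcal U^\perp$ are eyries of $A$. They are pairwise orthogonal, and a finite index subgroup of $A$ fixes each of them.

(2) If $W$ is homogeneous, every point of $F_W$ is a bounded distance from a point that is far from it in $\mathcal CW$. The bound is uniform, as there are finitely many orbits of domains. By (F2), $P_{\mathcal W}\subset Z_R(\mathcal W)$ for a uniform $R$. The assertions follow from the first paragraph and the distance formula. ∎

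Write $\mathcal U\preceq\mathcal V$ if every member of the family $\mathcal U$ is nested in a member of the family $\mathcal V$. Along a strictly ascending chain, the decreasing list of levels increases lexicographically. So such chains are finite.

**Definition 2.2.** A *product in $W$* is a family of at least two domains nested in $W$. A *flag* is a sequence
$$f=(\mathcal V_1,W_1,\dots,\mathcal V_k,W_k),$$
where $\mathcal V_1=\emptyset^\perp$, $W_i\in\mathcal V_i$, and $\mathcal V_{i+1}$ is a $\preceq$-maximal product in $W_i$. Omitting $W_k$ gives the *stem* $\sigma$ of $f$. We denote their stabilizers by $Q_f\le Q_\sigma$, and put
$$W_f=W_k,\qquad \mathcal U_f=\bigcup_i(\mathcal V_i\setminus\{W_i\}),\qquad \mathcal W_f=\mathcal U_f\cup\{W_f\},$$
$$F_f=F_{W_f},\qquad E_f=\prod_{U\in\mathcal U_f}F_U.$$
The flag, and the domain $W_f$, are *linear* if $F_f$ is a quasi-line.

**Lemma 2.3.** *For every flag, $\mathcal U_f^\perp=\{W_f\}$. There are finitely many orbits of flags. The group $Q_f$ has finite index in $\mathrm{Stab}(\mathcal W_f)$, is quasi-isometric to $F_f\times E_f$, and is f.p.*

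*Proof:* For $k=1$ the first claim holds because every domain is nested in a member of $\mathcal V_1$. For $k>1$, induction shows that the members of $\mathcal U_f^\perp$ are nested in $W_{k-1}$. One of them contains $W_k$. So $\mathcal U_f^\perp\cup(\mathcal V_k\setminus\{W_k\})$ is a product in $W_{k-1}$ above $\mathcal V_k$, and by maximality it equals $\mathcal V_k$.

It follows that $\mathcal W_f^\perp=\emptyset$. Every member of $\mathcal W_f$ ends some flag, so it is homogeneous. The first claim also shows that $f$ is determined by a chain of subsets of $\mathcal W_f$. Now apply Lemma 2.1(2). ∎

**Lemma 2.4.**

1. *If $\mathcal Y$ is a family with $\mathcal Y^\perp=\emptyset$ and $\mathcal Y\preceq\mathcal W_f$, then $\mathrm{Stab}(\mathcal Y)$ is virtually contained in $Q_f$.*
2. *For every domain $V$ there is a flag $f$ such that $V\sqsubseteq W_f$, no domain nested in $W_f$ is orthogonal to $V$, and $\mathrm{Stab}(V)$ is virtually contained in $Q_f$.*

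*Proof:* (1) A domain that is not nested in a member of $\mathcal W_f$ is transverse to, or properly contains, a member of $\mathcal Y$. So $\mathrm{Stab}(\mathcal Y)$ has uniformly bounded projections to all such domains. By (F2) it lies in a bounded neighborhood of $P_{\mathcal W_f}$, and hence of $Q_f$.

(2) Put $\mathcal Y=\{V\}\cup\{V\}^\perp$. Take a longest flag with $V\sqsubseteq W_f$ and $\mathcal Y\preceq\mathcal W_f$. If $V$ were orthogonal to a domain nested in $W_f$, the members of $\mathcal Y$ nested in $W_f$ would form a product. A maximal product above it would extend the flag. The last assertion follows from (1). ∎

## §3. The completion of a flag

Fix a flag $f$, and omit it from the notation. We identify $F$ with the Cayley graph of $Q$ for the generating set
$$\{g:\ d_V(1,g)\le C\ \text{ for all } V\sqsubseteq W\},$$
where $C$ is large. The hyperbolic space $X$ that (F4) associates with $F$ is the Cayley graph for the larger set $\Sigma$, in which we test only those $V\sqsubseteq W$ that are orthogonal to no domain nested in $W$. For these $V$, which include $W$, the map $\pi_V:X\to\mathcal CV$ is coarsely Lipschitz. All choices are made equivariantly in $f$.

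We recall a notion from [KKL]. Two points of a geodesic space lie in the same *leaf* if some geodesic between them is contained in every path between them. Leaves are closed subtrees. A space has *coarse type I* if, in all its asymptotic cones, all leaves are geodesically complete and branch everywhere.

**Lemma 3.1.** *If $f$ is linear, then $W$ is the only domain nested in $W$, and $\mathcal CW$ is a quasi-line. Otherwise $F$ has coarse type I, and there is $\epsilon_0$ with the following property. For every $x\in Q$ and every $\epsilon$ there is a finite set $S\subset Q$, such that every $g\in Q$ that moves the points of $S$ at most $\epsilon$ in $\mathcal CW$ satisfies $d_F(x,gx)\le\epsilon_0$.*

*Proof:* The action of $Q$ on $\mathcal CW$ is cobounded, so it has a loxodromic element $t$. The line $\langle t\rangle$ is thin. If $F$ is a quasi-line, this line is coarsely dense in $F$, which gives the first claim.

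Suppose that $d_W(x,x')\le c$, that $d_U(x,a)\le M$ and $d_U(x',a')\le M$ for all $U\sqsubsetneq W$, and that the geodesic $[a,a']$ in $\mathcal CW$ is far from $x$. Each $\rho^U_W$ is far from $[x,x']$ or from $[a,a']$. So BGI gives $d_U(x,x')\le 2M+\kappa$. Thus
$$d_F(x,x')\ \text{ is bounded in terms of $c$ and $M$.}\tag{$*$}$$

If $\mathcal CW$ is a quasi-line, apply $(*)$ with $a\in x\langle t\rangle$ and $a'\in x'\langle t\rangle$ far out toward the same end. It shows that $F\to\mathcal CW$ is a quasi-isometry, so $f$ is linear.

For non-linear $f$ there are therefore three thin rays $r_i(n)=g_it^{\pm n}$ with distinct endpoints in $\partial\mathcal CW$. Take $S=\{xr_1(n),xr_2(n),xr_3(n)\}$, with $n$ large in terms of $\epsilon$. If $g$ moves $S$ at most $\epsilon$, then $x$ and $gx$ are both coarse centers of the triangle $S$. So $d_W(x,gx)\le c$, with $c$ independent of $\epsilon$. Applying $(*)$ with $a=xr_1(n)$ and $a'=ga$ gives $\epsilon_0$.

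Any two of the three rays form a Morse line. Ultralimits of translates of such a line are geodesic lines contained in leaves ([DMS], Proposition 3.24). So in any asymptotic cone, three half-lines issue from every point in distinct directions of its leaf. Hence $F$ has coarse type I. ∎

For the rest of this section $f$ is not linear. For a finite set $S\subset Q$ put
$$O(S,\epsilon)=\{g\in Q:\ d_F(x,gx)\le\epsilon\ \text{ for all }x\in S\}.$$
By Lemma 3.1, the filter generated by these sets for a fixed $\epsilon\ge\epsilon_0$ does not depend on $\epsilon$. The sets are symmetric and are permuted by conjugation, and $O(S,\epsilon)^2\subset O(S,2\epsilon)$. So they define a group topology on $Q$.

Since $Q$ is quasi-isometric to $F\times E$, every ball of $F$ is covered by finitely many balls of some fixed radius. Recording the approximate images of the points of $S$, we see that every ball is covered by finitely many translates of any given neighborhood of $1$. Therefore the Hausdorff completion
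$$p:Q\to H=H_f$$
is locally compact. A subset of $Q$ is bounded in $F$ exactly when its image is precompact. So $H$ is compactly generated, and $p:F\to H$ is a quasi-isometry.

Let $K$ be a compact symmetric generating neighborhood in $H$. By density, $p$ is a quasi-isometry from $X$ to the Cayley graph of $H$ for $Kp(\Sigma)K$. We denote this graph by $X=X_f$ as well. By Lemma 3.1 and density, **only the identity of $H$ acts quasi-trivially on $X$**.

Let $\mu$ be a left Haar measure. A subgroup is *of general type* if it contains two independent loxodromics of $X$. It then contains a discrete non-abelian free group. A locally compact group is *two-ended* if it has a discrete cocompact infinite cyclic subgroup. If it is totally disconnected, it then has a compact open normal subgroup with quotient $\mathbb Z$ or $D_\infty$.

**Proposition 3.2.**

1. *$H$ is unimodular, and its compact subgroups have bounded measure.*
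2. *For every $\epsilon$ there are $\ell,M$ such that, if $d_X(x,y)\ge\ell$, then the elements that move both $x$ and $y$ at most $\epsilon$ lie in a compact set of measure at most $M$.*
3. *An open subgroup that is unbounded in $X$ contains a loxodromic, and is two-ended or of general type. A normal subgroup of a subgroup of general type is precompact or of general type.*
4. *Either $H$ is totally disconnected, or it is a virtually connected Lie group and $\mathrm{Out}(H)$ is finite.*
5. *If $\mathrm{Stab}(W)$ acts weakly acylindrically on $\mathcal CW$, then $H$ is discrete.*

*Proof:* (1) We count as one does for approximate lattices [Bj-Ha]. Let $Y\subset Q$ be the set of $g$ with $d_V(1,g)\le C$ for all $V$ nested in members of $\mathcal U_f$. It is symmetric. For $A\subset H$ put $n(A)=|Y\cap p^{-1}(A)|$.

For large $C$ and $K$ we have $p(Y)K=H$, and $n(hK)\le c$ for some $c$ and all $h$. For compact $A$ this gives
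$$\mu(A)\le\mu(K)\,n(AK)=\mu(K)\,n(KA^{-1})\le c\,\mu(KA^{-1}K).$$
Take $A=KhK$. Finitely many left translates of $K$ cover $K^2$, and so do finitely many right translates. Hence $\mu(A)\le c'\mu(A^{-1})$, with $c'$ independent of $h$. So the modular function is bounded, and therefore trivial.

A compact subgroup of positive measure is open, and its preimage is bounded in $F$. By (F5) this preimage has an orbit of uniformly bounded diameter. So the subgroup is conjugate into a fixed compact set.

(2) We adapt the proof of [BHS1, Theorem 14.3], using the structure on $F$ with top space $X$. All bounds below depend only on $\epsilon$, and $\ell$ is chosen last. We may take $x,y\in Q$. Let $\Omega\subset Q$ be the set of elements that move both points at most $\epsilon$. By density and (1), it suffices to cover $\Omega$ by boundedly many translates of a set $\{g:d_F(z,gz)\le C\}$, with $C$ bounded.

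Take a hierarchy path from $x$ to $y$, and a point $z_0$ on it near the midpoint in $X$. The elements of $\Omega$ move $z_0$ at most some $\epsilon'$ in $X$. If $\rho^V_X$ is within a bounded distance of $z_0$, then BGI gives $d_V(x,gx)\le\kappa$ and $d_V(y,gy)\le\kappa$ for $g\in\Omega$.

Suppose first that $d_U(x,y)\le10\kappa$ whenever $\rho^U_X$ is $(\epsilon'+\kappa)$-close to $z_0$. For these $U$, the path and its translate by $g\in\Omega$ both project near $\pi_U(x)$. For the other $U$, BGI bounds $d_U(z_0,gz_0)$. So $d_F(z_0,gz_0)$ is bounded.

Otherwise there is $U$, with $\rho^U_X$ boundedly close to $z_0$, that is maximal among the non-top domains satisfying $d_U(x,y)>10\kappa$. For $g\in\Omega$ we get $d_{gU}(x,y)>8\kappa$, and $d_V(x,y)\le12\kappa$ for every non-top $V$ that properly contains $gU$. Replace $x,y$ by points of the path on either side of $z_0$, at a large but bounded $X$-distance from it. This changes these numbers by at most $2\kappa$. By (F1), there are boundedly many domains $gU$ with $g\in\Omega$.

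Let $z\in F$ agree with $x$ on the domains nested in or orthogonal to $U$, and with $\rho^U$ on the others. For $V$ of the first kind, $\rho^V_X$ is close to $\rho^U_X$. If $g,h\in\Omega$ and $gU=hU$, then $h^{-1}g$ fixes $U$, and $d_V(x,h^{-1}gx)\le\kappa$ for these $V$. So $d_F(z,h^{-1}gz)$ is bounded, as required.

(3) Let $A$ be an open subgroup that fixes $\xi\in\partial X$, with Busemann quasimorphism $\beta$. Let $K_0$ be a compact neighborhood of $1$ in $A$, and fix $r$. If $|\beta(a_i)|\le r$ for finitely many $a_i\in A$, then $\bigcup a_iK_0$ moves all sufficiently distant points of a quasigeodesic ray to $\xi$ by an amount that depends only on $r$ and $K_0$. By (2) this union has bounded measure.

So $\{|\beta|\le r\}$ is precompact. If $\beta=0$, then $A$ is compact. Otherwise a loxodromic generates a cocompact subgroup. The first claim now follows from Gromov's classification of actions on hyperbolic spaces.

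An unbounded normal subgroup of a group of general type is of general type. A bounded one moves all points of an orbit of the larger group by a uniform amount, so it is precompact by (2).

(4) Since $F$ is not a quasi-line, $H$ is of general type. A bounded normal subgroup acts quasi-trivially, so every non-trivial normal subgroup is of general type. In particular the amenable radical is trivial.

By [Bu-Mon, Theorem 3.3.3], $H^0$ is then a center-free semisimple Lie group, its centralizer $Z$ is totally disconnected, and $H^0\times Z$ has finite index. Two subgroups of general type cannot commute, so $H^0=1$ or $Z=1$. In the second case $\mathrm{Aut}(H)$ embeds in $\mathrm{Aut}(H^0)$, in which $H^0$ has finite index.

(5) Take $x,y$ far apart in $\mathcal CW$. By weak acylindricity ([Se1], Definition 2.1), $O(\{x,y\},\epsilon_0)$ meets finitely many cosets of the subgroup that acts quasi-trivially on $\mathcal CW$. This subgroup lies in $\ker p$ by Lemma 3.1. ∎

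If $N\le H$ is compact and open, then $p^{-1}(N)$ is at finite Hausdorff distance from a fiber $\{\mathrm{pt}\}\times E$. In particular it is f.p. The next lemma will supply the modular automorphisms.

**Lemma 3.3.** *Let $N$ be a compact open subgroup of $H$ that is normal in a subgroup $A$. Suppose that $A/N$ is infinite cyclic, or is the fundamental group of a compact hyperbolic 2-orbifold. Then $A$ has a normal subgroup $D$ with $D\cap N=1$ and $[A:DN]<\infty$.*

*Proof:* Put $\Lambda=p^{-1}(N)$, and let $g\in p^{-1}(A)$. After multiplying $g$ by an element of $\Lambda$, its $E$-coordinate is bounded. Then $g$ conjugates a fixed finite generating set of $\Lambda$ into a fixed set that is bounded in both $F$ and $E$, hence finite.

So $p^{-1}(A)$ has finite image in $\mathrm{Out}(\Lambda)$. Let $D_1$ be the image in $H$ of the centralizer of $\Lambda$ in $p^{-1}(A)$. It is normal in $A$, the subgroup $D_1N$ has finite index, and $D_1\cap N=p(Z(\Lambda))$.

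We claim that $p(Z(\Lambda))$ is finite. Let $Q_0\le Q$ be the finite index subgroup that fixes every member of $\mathcal U_f$, and the ends of the linear ones. Put $Z=Z(\Lambda)\cap Q_0$. For $V\in\mathcal U_f$, the group $\Lambda\cap Q_0$ is cobounded on $F_V$, so the elements of $Z$ act quasi-trivially on $F_V$. If $V$ is not linear, Lemma 3.1 shows that $Z$ is bounded in $F_V$. It is also bounded in $F$.

Fix $g\in Q_0$. The commutators $[g,z]$, $z\in Z$, are bounded in all these factors. They are bounded in the linear factors too, since commutators of end-preserving isometries of a quasi-line move points by a uniformly bounded amount. So there are finitely many of them, and $g$ centralizes a finite index subgroup of $Z$. As $Q_0$ is f.g., a finite index subgroup of $Z$ is central in $Q_0$. That subgroup acts quasi-trivially on $F$, so it lies in $\ker p$.

Thus $D_1$ is an extension, with finite kernel, of a finite index subgroup of $A/N$. Such a group is f.g. and virtually torsion-free. Let $D$ be a characteristic torsion-free subgroup of finite index in $D_1$. ∎

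## §4. A higher rank Makanin–Razborov diagram of an HHG

We first show that the flags are canonical. We use [KKL, Theorem B]. It states that a quasi-isometry between products of a Euclidean space and finitely many spaces of coarse type I induces a bijection between the factors of coarse type I, and quasi-isometries between corresponding factors that coarsely commute with the projections.

**Theorem 4.1.** *An isomorphism $\varphi:G\to G'$ of HHGs induces bijections between their stems and between their non-linear flags, with $\varphi(Q_\sigma)=Q_{\varphi\sigma}$ and $\varphi(Q_f)=Q_{\varphi f}$. The map $\varphi:F_f\to F_{\varphi f}$ is a quasi-isometry, and it extends to a topological isomorphism $H_f\to H_{\varphi f}$.*

*Proof:* We argue by induction on the length, starting with the stem $(\mathcal V_1)$, whose stabilizer is $G$.

Suppose that $\varphi(Q_\sigma)=Q_{\sigma'}$, and that $\varphi$ induces a quasi-isometry between the products $\prod F_V$ over the last families of these stems. By Lemma 3.1 and [KKL], each non-linear member $V$ has a partner $V'$ such that $\varphi$ induces a quasi-isometry $F_V\to F_{V'}$. This property determines $V'$. So the correspondence is equivariant, and it matches the stabilizers of the resulting flags. A quasi-isometric isomorphism takes $O(S,\epsilon_0)$ into $O(\varphi S,\epsilon)$ for a fixed $\epsilon$. Hence it extends to the completions.

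Now suppose that $f,f'$ are matched. Let $\sigma=(f,\mathcal V)$ be a stem, and put $A=\varphi(Q_\sigma)$.

The closure of $p(Q_\sigma)$ in $H_f$ is open. Indeed, choose $x,y\in Q_f$ very far apart in every member of $\mathcal V$. If $g\in O(\{x,y\},\epsilon_0)$, then $d_{gV}(x,y)>\kappa$ for all $V\in\mathcal V$. So this neighborhood meets finitely many cosets of $Q_\sigma$. It follows that the image of $A$ in $H_{f'}$ has open closure too.

If $A$ were unbounded in $X_{f'}$, this closure would contain a loxodromic. By (F4), $A$ would contain a Morse quasigeodesic of $F_{f'}$, and so $Q_\sigma$ would contain one of $F_f$. But in the metric of $F_f$, the group $Q_\sigma$ is quasi-isometric to a product of at least two unbounded spaces. So $A$ is bounded in $X_{f'}$.

Let $\mathcal Y$ be the set of eyries of $A$ that are nested in $W_{f'}$. Some element of $Q_\sigma$ is loxodromic on a member of $\mathcal V$. Its image generates a cyclic group that is unbounded in $F_{f'}$, so by (F3) it is unbounded in some domain nested in $W_{f'}$. All eyries of $A$ are nested in members of $\mathcal W_{f'}$. Hence $\mathcal Y\neq\emptyset$.

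Put $\mathcal Y^+=\mathcal Y\cup(\mathcal U_{f'}\cup\mathcal Y)^\perp$. This is an $A$-invariant family, nested in $W_{f'}$ by Lemma 2.3. Since $A$ is bounded in $X_{f'}$, each member of $\mathcal Y$ is orthogonal to a domain nested in $W_{f'}$. So $\mathcal Y^+$ is a product. Choose a maximal product $\mathcal V'$ above it, and put $\sigma'=(f',\mathcal V')$. By Lemma 2.4(1), applied to $\mathcal U_{f'}\cup\mathcal Y^+$, the group $A$ is virtually contained in $Q_{\sigma'}$.

In the same way, $\varphi^{-1}(Q_{\sigma'})$ is virtually contained in the stabilizer of a stem $(f,\mathcal V'')$. Then so is $Q_\sigma$. Comparing unbounded projections gives $\mathcal V\preceq\mathcal V''$, and so $\mathcal V=\mathcal V''$.

Thus $\varphi(Q_\sigma)$ is commensurable with $Q_{\sigma'}$, and this determines $\mathcal V'$. The correspondence is therefore an equivariant bijection, and $\varphi(Q_\sigma)=Q_{\sigma'}$. The quasi-isometry $F_f\to F_{f'}$ restricts to a quasi-isometry between the two products. This completes the induction. ∎

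Applied to the identity map between two structures on $G$, the theorem shows that the maps $Q_f\to H_f$ depend only on the group $G$.

Suppose that $H=H_f$ is totally disconnected, and let $\Lambda$ be the preimage of a compact open subgroup. In a minimal $Q$-tree in which $\Lambda$ is elliptic, every edge is fixed by the intersection of two conjugates of $\Lambda$. So these trees are exactly the minimal $H$-trees with open stabilizers. The same holds for an open subgroup of $H$ and its preimage.

JSJ trees exist for a f.p. group, over any class of subgroups closed under conjugation and taking subgroups, relative to a f.g. subgroup ([Gu-Le], Theorem 2.20). Take such a tree for $Q$, relative to $\Lambda$, over the subgroups with precompact image. These subgroups are virtually contained in $\Lambda$, so they are universally elliptic. We obtain a maximal splitting of $H$ over compact open subgroups, as in Dunwoody's accessibility theorem.

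Its non-compact vertex groups are the *pieces* of $H$. They are canonical, and fall into finitely many conjugacy classes. They do not split over compact open subgroups, so they are not two-ended. Their preimages are f.p., being vertex groups of a splitting of a f.p. group over f.p. groups. If $H$ is not totally disconnected, its only piece is $H$.

**Definition 4.2.** A *decomposition* $\Delta$ of a piece $L$ is a finite graph of groups decomposition, possibly trivial, with open two-ended edge groups, in which some vertices are marked as *surface vertices*. The group of a surface vertex has a compact open normal subgroup $N$. The quotient is the fundamental group of a compact hyperbolic 2-orbifold, and the incident edge groups map into boundary subgroups.

The group $\mathrm{Mod}(\Delta)$ is generated by:

1. inner automorphisms;
2. Dehn twists by central elements of edge groups;
3. the natural extensions of automorphisms of surface vertex groups that fix $N$ pointwise and act by a conjugation on each incident edge group.

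For a stem $\sigma$, let $Q_\sigma^+$ be the intersection of the subgroups of $Q_\sigma$ of index at most $2^rr!$, where $r$ bounds the size of a family. It fixes every linear member $V$ of the last family, and both ends of $\mathcal CV$. Up to a bounded error, its action on $\mathcal CV$ is by translations, given by a Busemann quasimorphism $\beta_V$.

**Theorem 4.3 (cf. [Se1], Theorems 2.7 and 3.4).** *Let $G$ be any HHG. Choose representatives of the finitely many orbits of flags and stems, and of the conjugacy classes of their pieces. Fix compact generating sets of the pieces and finite generating sets of the groups $Q_\sigma^+$. There are decompositions $\Delta_L$ of the pieces, and a constant $b$, with the following properties.*

1. *For every $\varphi\in\mathrm{Aut}(G)$ and every chosen piece $L$ of a group $H_f$,*
$$\varphi|_L=\tau\circ\nu,$$
*where $\nu\in\mathrm{Mod}(\Delta_L)$, and $\tau:L\to H_{\varphi f}$ has displacement at most $b$ in $X_{\varphi f}$.*
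2. *For every $\varphi\in\mathrm{Aut}(G)$, every chosen stem $\sigma$, and every linear flag $(\varphi\sigma,V)$, the quasimorphism $\beta_V\circ\varphi$ differs by at most $b$, on the generators of $Q_\sigma^+$, from a homomorphism $Q_\sigma^+\to\mathbb Z$.*
3. *For every domain $V$ there is a flag $f$ such that $Q_f$ virtually contains $\mathrm{Stab}(V)$. Either $f$ is linear and $V=W_f$, or $f$ is non-linear and $\pi_V:X_f\to\mathcal CV$ is coarsely Lipschitz.*
4. *If $f$ is non-linear and $\mathrm{Stab}(W_f)$ acts weakly acylindrically on $\mathcal CW_f$, then $H_f$ is a discrete quotient of $Q_f$, and the edge groups of its decompositions $\Delta_L$ are virtually cyclic.*

*Proof:* Part (3) follows from Lemmas 2.4 and 3.1. Part (4) follows from Proposition 3.2(5).

In (2) the quasimorphisms have uniformly bounded defect. So their values on the generators satisfy the finitely many abelianized relations of $Q_\sigma^+$ up to a bounded error. Such a vector is a bounded distance from an integer solution.

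We turn to (1). After composing with inner automorphisms and separating finitely many cases, we may assume that all the maps $\varphi$ take $H=H_f$ to a fixed group $H'$, and $L$ to a fixed piece $L'$. Let $X'$ be the hyperbolic space of $H'$. In the Lie case there are finitely many such maps up to conjugation, and we are done.

So let $H$ be totally disconnected. By Proposition 3.2(1), we can normalize both Haar measures so that the supremum of the measures of compact subgroups is 1. Then **every $\varphi$ preserves the measure**.

Call a closed subgroup *elementary* if it is an extension of a discrete virtually polycyclic group, with compact kernel. Such a group is never of general type. The class is closed under taking closed subgroups.

The class also contains every closed subgroup $A$ that has an elementary normal subgroup $A_1$ such that $A/A_1$ has a dense virtually cyclic subgroup. To see this, factor out the largest compact normal subgroup of $A_1$, so that $A_1$ is discrete and f.g. The quotient $A/A_1$ is discrete or compact. The discrete case is clear. In the compact case, a small compact open subgroup centralizes $A_1$, so it has finitely many conjugates. Their intersection is the required kernel.

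Put $R=p^{-1}(L)$, and choose $\Lambda\le R$. Let $\mathcal A$ consist of the subgroups of $R$ whose image has elementary closure. Let $T$ be a minimal JSJ tree of $R$ over $\mathcal A$ relative to $\Lambda$, and let $T'$ be such a tree for $L'$. The edge groups of $T$ in $L$ are open, elementary and non-compact. Their preimages are f.p., and hence so are the preimages $R_v$ of the vertex groups $L_v$.

As usual, a vertex is *rigid* if its group is elliptic in every tree over $\mathcal A$ relative to $\Lambda$. Otherwise it is *flexible*.

**Lemma 4.4.**

1. *A flexible vertex group either has a non-compact elementary normal subgroup, or satisfies the conditions on a surface vertex in Definition 4.2. We mark the vertices of the second kind.*
2. *Every $\varphi$ maps surface vertex groups onto surface vertex groups, respecting the compact kernels and the boundary subgroups.*
3. *If $g$ lies in an edge group, then the translation length of $\varphi(g)$ in $X'$ is bounded independently of $\varphi$.*

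*Proof:* (1) In an $L$-tree with open stabilizers, an elementary group fixes a point or preserves a line. Indeed, its virtually polycyclic quotient acts on the fixed subtree of its compact kernel. Thus the groups in $\mathcal A$ are *slender in trees*. The closure properties above give the stability condition (SC) of [Gu-Le], with fibers in $\mathcal A$.

Under these two hypotheses, [Gu-Le, Theorem 6.36] states that a flexible $R_v$ is slender in trees or is QH. In the first case it preserves a line in a tree in which it is not elliptic, so $R_v\in\mathcal A$.

In the QH case there is a normal subgroup $J\in\mathcal A$ such that $\Pi=R_v/J$ is a compact hyperbolic 2-orbifold group. The incident edge groups and $\Lambda\cap R_v$ have finite or peripheral images in $\Pi$. We may assume that $N=\overline{p(J)}$ is compact.

The image of $\Lambda\cap R_v$ is commensurated in $\Pi$, so it is finite. As $K$ runs over the compact open subgroups of $L_v$, the finite images of $p^{-1}(K)$ have a smallest member. It is normal in $\Pi$, hence trivial. So $N$ is open and $L_v/N=\Pi$. The incident edge groups are non-compact, so they are two-ended and peripheral.

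(2) Every boundary subgroup contains the image of an incident edge group with finite index. Otherwise an arc with ends on that boundary component would split $L$ over a finite extension of $N$ ([Gu-Le], Lemma 5.16).

The tree $T$, transported by $\varphi$, is a JSJ tree for $L'$. So it has the same elliptic subgroups as $T'$, and it is the image of an equivariant map from $T'$. In particular, for every edge group $C$ of $T$, the group $\varphi(C)$ contains an edge group $C'$ of $T'$.

A surface vertex group $L_v$ fixes no edge, so $\varphi(L_v)$ is a vertex group $L'_{v'}$. It is flexible, and it has no non-compact elementary normal subgroup. So $v'$ is a surface vertex. The kernels correspond, being the largest compact normal subgroups.

If $C$ is incident to $v$, then $C'$ has finite index in $\varphi(C)$. It fixes $v'$ and some edge, hence an edge at $v'$. So $\varphi(C)$ is peripheral, and boundary subgroups correspond.

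(3) Suppose that $\varphi(C)$ contains a loxodromic. By Proposition 3.2(3) it is two-ended, and $C'$ has finite index in it. The translation length of $\varphi(g)$ is proportional to the translation length of $g$ in the quotient $\mathbb Z$ or $D_\infty$ of $C$. The constant of proportionality is at most the least positive translation length in $C'$. There are finitely many conjugacy classes of groups $C'$. ∎

We recall two facts about $X'$, in which $c$ depends only on the hyperbolicity constant. A group with bounded orbits moves a coarse center of any orbit at most $c$. An isometry that moves the ends of a long geodesic by much less than its length acts on the middle third as a translation, by plus or minus its translation length, up to an error $c$. We fix $\epsilon_1$ much larger than $c$, and let $M_1$ be the corresponding bound in Proposition 3.2(2).

**Proposition 4.5.** *If $v$ is not a surface vertex, then the maps $\varphi|_{L_v}$ have uniformly bounded displacement in $X'$.*

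*Proof:* Generate $L_v$ by a compact open subgroup $K$ and a finite set $S$. Suppose that the displacements $\lambda_n$ of some maps $\varphi_n$ tend to infinity. Choose points $o_n$ that are moved at most $c$ by $\varphi_n(K)$, and at most $4\lambda_n$ by $\varphi_n(S)$.

Rescale by $\lambda_n$ and pass to an ultralimit. Let $Y$ be the subtree of the limit real tree that is spanned by the orbit of $o=(o_n)$. Statements about $n$ below hold almost surely for the ultrafilter.

For $g,h\in L_v$ put $K_{g,h}=gKg^{-1}\cap hKh^{-1}$. The group $\varphi_n(K_{g,h})$ moves the whole geodesic $[\varphi_n(g)o_n,\varphi_n(h)o_n]$ by a bounded multiple of $c$. Hence the stabilizers of points and arcs of $Y$ are open, and $R_v$ has the same orbits as $L_v$.

*There is no global fixed point.* Suppose there is one, and let $s\in S$ maximize $d(o,so)$. Then $K$ and $S$ fix the midpoint of $[o,so]$. Since $K$ is a finite union of cosets of $K_{1,s}$, the set $\varphi_n(K\cup S)$ moves the midpoint of $[o_n,\varphi_n(s)o_n]$ by $o(\lambda_n)$, uniformly. This contradicts the definition of $\lambda_n$.

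*The vertex is rigid.* By Lemma 4.4(3), the f.g. incident edge groups in $R_v$ fix points of $Y$. If $L_v$ were two-ended, it would differ from $L$, so it would have an incident edge group of finite index, and would fix a point. Hence $\varphi_n(L_v)$ is of general type. By Proposition 3.2(3), $L_v$ has no non-compact elementary normal subgroup. So $R_v\notin\mathcal A$, and $v$ is rigid by Lemma 4.4(1).

*Arc stabilizers.* Let $A\le L_v$ be the pointwise stabilizer of an arc $I\subset[go,ho]$. Let $a_1,\dots,a_r\in A$, and suppose that each $a_i$ is a commutator of elements of $A$ or has non-loxodromic image under $\varphi_n$. Then $\varphi_n(\bigcup a_iK_{g,h})$ moves the middle third of a segment approximating $I$ at most $\epsilon_1$. Since $\varphi_n$ preserves the measure,
$$\mu\Big(\bigcup_i a_iK_{g,h}\Big)\le M_1 .$$
So the commutators of $A$ form a precompact set. Moreover, either $\mu(A)\le M_1$ and $A$ is compact, or $\varphi_n(a)$ is loxodromic for some $a\in A$.

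In the second case fix one such $n$. For $a'\in A$ the commutators of $a'$ with the powers of $a$ form a precompact set, so $\varphi_n(a')$ fixes the endpoints of $\varphi_n(a)$. The same holds for every arc stabilizer that contains $A$. The stabilizer of these endpoints is open, hence two-ended, and $\varphi_n(A)$ has finite index in it.

It follows that arc stabilizers are elementary, and that their ascending chains stabilize. So the action of $R_v$ on its minimal subtree is stable. This subtree is not a line, since $R_v\notin\mathcal A$.

We apply [Be-Fe, Theorems 9.5 and 9.6]. A f.p. group with a non-trivial minimal stable action on a real tree other than a line splits, relative to any finite set of f.g. elliptic subgroups, over an extension of a cyclic group whose kernel fixes an arc. So $R_v$ splits over a group in $\mathcal A$, relative to $\Lambda\cap R_v$ and the incident edge groups. This splitting refines $T$, which contradicts the rigidity of $v$. ∎

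**Lemma 4.6.** *For every $\varphi$ there is a product $\nu_1$ of surface automorphisms such that $\varphi\nu_1$ has uniformly bounded displacement on every vertex group.*

*Proof:* Let $v$ be a surface vertex, with $\Pi=L_v/N$ and representative boundary subgroups $B_1,\dots,B_r$. Take $D$ from Lemma 3.3, and put $\Phi=L_v/DN$. Then $L_v$ is the fiber product of $\Pi$ and $L_v/D$ over the finite group $\Phi$.

The tuples $(\alpha,\gamma_1,\dots,\gamma_r)$, where $\alpha\in\mathrm{Aut}(\Pi)$ acts on $B_i$ as conjugation by $\gamma_i\in\Pi$, form a group. Consider those for which $\alpha$ preserves the map $\Pi\to\Phi$ and every $\gamma_i$ maps to $1\in\Phi$. They form a subgroup of finite index.

For such a tuple, $\alpha\times\mathrm{id}$ is an automorphism of $L_v$. It fixes $N$ pointwise, and acts on the preimage of $B_i$ as conjugation by $(\gamma_i,1)$. The groups $\mathrm{Out}(B_i)$ are finite. So surface automorphisms realize a finite index subgroup of the automorphisms of $\Pi$ that permute the conjugacy classes of boundary subgroups.

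By Lemma 4.4(2), after a surface automorphism at $v$ and a conjugation, $\varphi$ induces one of finitely many isomorphisms between orbifold groups. It then maps a compact generating set of $L_v$ into a fixed compact set. A surface automorphism at $v$ acts by conjugation on the vertex groups in the other orbits. So we can treat the surface vertices one at a time, and Proposition 4.5 covers the other vertices. ∎

Put $\psi=\varphi\nu_1$. It is an open embedding that preserves the measure, because each surface automorphism fixes an open subgroup pointwise.

**Lemma 4.7.** *There is a product $\nu_2$ of Dehn twists along two-ended edges such that $\psi\nu_2$ has uniformly bounded displacement on $L$.*

*Proof:* Present $L$ by vertex groups and stable letters $t_e$, with $t_e=1$ on a maximal subtree. For each vertex choose $x_v\in X'$ that is moved a bounded amount by the images of the generators of $L_v$.

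Let $e$ be an edge from $v$ to $w$, with group $C\le L_v\cap t_eL_wt_e^{-1}$. Put $x=x_v$ and $y=\psi(t_e)x_w$. The image of any compact subset of $C$ moves $x$ and $y$ by an amount that is bounded independently of $\psi$.

Fix a compact subset of $C$ of measure greater than $M_1$. If $d(x,y)$ is large enough, the image of some element $a$ of this subset moves a point of the middle third of $[x,y]$ more than $\epsilon_1$. So $\psi(a)$ is loxodromic, with translation length large compared with $c$. Hence $x$ and $y$ are boundedly close to its quasi-axis, and $\psi(C)$ is two-ended.

A fixed element of $C$ that reverses this axis cannot move two very distant points near it by a bounded amount. So, for $d(x,y)$ large enough, $C$ has a compact open normal subgroup with quotient $\mathbb Z$. The subgroup $D=\langle z_e\rangle$ of Lemma 3.3 is normal and embeds in this quotient, so it is central.

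The points $\psi(z_e)^ky$ run along the whole quasi-axis with bounded steps. So $d(x_v,\psi(u_et_e)x_w)$ is uniformly bounded for some power $u_e$ of $z_e$. If $d(x,y)$ was not large, put $u_e=1$.

The product $\nu_2$ of the twists by the elements $u_e$ acts on each $L_v$ as conjugation by some $g_v$, and sends $t_e$ to $g_vu_et_eg_w^{-1}$. Put $x_v'=\psi(g_v)x_v$. Under $\psi\nu_2$, the generators of $L_v$ move $x_v'$ a bounded amount, and
$$d\big(x'_v,\psi\nu_2(t_e)x'_w\big)=d\big(x_v,\psi(u_et_e)x_w\big)$$
is bounded. The graph is finite and connected, so $\psi\nu_2$ has bounded displacement. ∎

Let $\Delta_L$ be obtained from $T$ by collapsing the edges whose groups are not two-ended. This keeps the surface vertices and the edges along which we twisted. So $\nu=(\nu_1\nu_2)^{-1}$ belongs to $\mathrm{Mod}(\Delta_L)$, and $\tau=\varphi\nu_1\nu_2$ is the required map. This proves Theorem 4.3. ∎

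## §5. Automorphisms and finitely generated subgroups

The theorems of [Se1] end with the assertion that the diagram is non-trivial when $\mathrm{Out}(G)$ is infinite. In this section we prove an intrinsic counterpart for every HHG and for its f.g. subgroups. Recall that $G$ is *colorable* if it has a finite index subgroup whose orbits consist of pairwise transverse domains.

**Theorem 5.1.** *Let $\Gamma$ be a f.g. subgroup of an HHG $G$. Suppose that the restrictions to $\Gamma$ of the automorphisms of $G$ fall into infinitely many conjugacy classes. Then $\Gamma$ acts with unbounded orbits on a finite dimensional CAT(0) cube complex. If $G$ is colorable, then a finite index subgroup of $\Gamma$ splits non-trivially.*

*In particular, these conclusions hold for $\Gamma=G$ whenever $\mathrm{Out}(G)$ is infinite.*

*Proof:* Suppose that one of the conclusions fails. By inducing actions, it fails for all finite index subgroups of $\Gamma$, and none of these subgroups splits. Take automorphisms $\varphi_n$ that are pairwise non-conjugate on $\Gamma$, and a non-principal ultrafilter. Statements about $n$ hold almost surely.

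It suffices to find a finite index subgroup of $\Gamma$ whose displacement in $G$ under $\varphi_n$ is bounded. Indeed, by (F5), taking the barycenter of the translates of a base point by coset representatives then bounds the displacement of $\Gamma$. This leaves finitely many conjugacy classes, a contradiction. So we may replace $\Gamma$ by finite index subgroups finitely many times.

**Lemma 5.2.** *If $\varphi_n(\Gamma)$ fixes a domain $U_n$, then a finite index subgroup of $\Gamma$ has bounded displacement in $\mathcal CU_n$.*

*Proof:* After conjugating, $U_n=V$ is constant. Let $f$ be the flag of Theorem 4.3(3). A f.g. group has finitely many subgroups of each index, so we may assume that $\varphi_n(\Gamma)\le Q_f$.

If $f$ is linear, we may assume that the ends of $\mathcal CV$ are fixed. If the displacement were unbounded, the rescaled quasimorphisms $\beta_V\circ\varphi_n$ would converge to a non-trivial homomorphism $\Gamma\to\mathbb R$. Then $\Gamma$ would split.

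Otherwise write $\varphi_n^{-1}f=g_nf_0$, with $f_0$ fixed. The group $\Gamma$ stabilizes this flag. By Lemma 2.3 we can choose $g_n$ in its coset so that it agrees coarsely with $1$ on all domains nested in members of $g_n\mathcal W_{f_0}$. For a generator $s$ of $\Gamma$, all the coordinates of $g_n$ and $sg_n$ are then boundedly close. So the embedding $\iota(\gamma)=g_n^{-1}\gamma g_n$ of $\Gamma$ in $Q_{f_0}$ does not depend on $n$.

Apply Theorem 4.3(1) to $\varphi_n\circ\mathrm{ad}(g_n)$. The Lie case is immediate. In the other case, since $\Gamma$ does not split, $p\iota(\Gamma)$ is precompact or is conjugate into a vertex group of some $\Delta_L$.

At a surface vertex its image in the orbifold group is finite, because an infinite f.g. subgroup of that group virtually maps onto $\mathbb Z$. So it is again precompact. The images of a precompact subgroup have bounded orbits, hence uniformly bounded displacement. On the other vertex groups, modular automorphisms act by conjugation. In all cases the displacement in $X_f$ is bounded, and hence so is the displacement in $\mathcal CV$. ∎

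Through $(\varphi_n)$, the group $\Gamma$ acts on the ultrapowers of $G$ and of the set of domains. For a domain $U=(U_n)$ of the ultrapower, a *galaxy* is a class of points at finite mutual distance in the ultraproduct of the spaces $\mathcal CU_n$.

Given a base point $x$ in the ultrapower of $G$, let $c_U(g)$ be the galaxy of $\pi_U(gx)$. Call $U$ *active* if $c_U$ is not constant on $\Gamma$. If no domain is active, the uniqueness axiom bounds the displacement in $G$. So it suffices to lower the maximal level $k$ of an active domain, by changing $x$ and passing to a finite index subgroup.

For each $g$, the distances $d_V(x,gx)$ at levels above $k$ have a common finite bound. By (F1), $c_U(1)\ne c_U(g)$ for only finitely many $U$ of level $k$. In particular, there are finitely many orbits of active domains of level $k$.

*Finite orbits.* Let $U$ be an active domain of level $k$ with a finite orbit. By Lemma 5.2 we may assume that $\Gamma$ fixes $U$ and one of its galaxies. As in the proof of [Se1, Theorem 3.3], take a generator $s$ that maximizes $d_U(x,sx)$. Replace $x$ by a point of a hierarchy path from $x$ to $sx$ that projects near the midpoint in $U$.

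By hyperbolicity every generator moves this midpoint a finite distance, so $U$ is no longer active. In an inactive domain the whole path projects into the constant galaxy, so no new active domain appears. After finitely many steps, all active domains of level $k$ have infinite orbits.

*Infinite orbits.* Let $\mathcal D$ be the set of these domains. For $U\in\mathcal D$ and a value $\gamma$ of $c_U$, consider the wall that separates $c_U^{-1}(\gamma)$ from its complement in $\Gamma$. Finitely many walls separate any two elements. Each partition of $\Gamma$ arises boundedly many times, since some translate of it separates $1$ from a generator.

Walls of the same domain do not cross. By the Behrstock inequality, walls of transverse domains do not cross. Distinct domains of the same level are not nested. So crossing walls come from orthogonal domains, and the dual cube complex [Sa] is finite dimensional. If $G$ is colorable, we may assume that $\Gamma$ preserves the finitely many colors, and the walls of each color are dual to a tree.

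In either case our assumption forces bounded orbits. So the set $A=\{(U,c_U(1)):U\in\mathcal D\}$ satisfies $\sup_g|A\triangle gA|<\infty$. By [BPP], such a set differs by finitely many elements from an invariant set.

Since all orbits in $\mathcal D$ are infinite, this invariant set contains exactly one pair $(U,\gamma_U)$ for each $U\in\mathcal D$. Let $\mathcal E$ be the finite set of $U$ with $c_U(1)\ne\gamma_U$. Then $c_U(g)=\gamma_U$ whenever $U\notin g\mathcal E$.

By Neumann's lemma there are $g,h\in\Gamma$ such that $\mathcal E$, $g\mathcal E$ and $h\mathcal E$ are pairwise disjoint. Replace $x$ by a coarse median of $x,gx,hx$. For every $U\in\mathcal D$, at least two of these three points project into $\gamma_U$, so the median does too. The choice of $\gamma_U$ is equivariant, so no member of $\mathcal D$ remains active. Inactive domains stay inactive. The maximal active level has dropped, and the theorem follows. ∎
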